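\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\av}{av}

\title[NLS approximation in thermal equilibrium]{On the NLS approximation for the nonlinear Klein-Gordon equation in thermal equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We justify the NLS approximation for one-dimensional nonlinear Klein-Gordon equations with data sampled from the Gibbs measure on the line, at a temperature of order $\e$. The envelope at any wave number is then asymptotically white noise, which does not decay and is not even locally in the critical space $H^{-1/2}$. On the time interval $[-L/\e^2,L/\e^2]$, with $L$ arbitrary, the envelope converges modulo a time-dependent phase to a white noise solution of the focusing or defocusing cubic NLS. This solution is determined by its initial data. The same holds for energy class wave packets on a thermal background.
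\end{abstract}

\maketitle

\section{Introduction}

The cubic nonlinear Schr\"odinger equation (NLS) is expected to govern slow modulations of weakly nonlinear dispersive waves, whatever the underlying equation. For smooth envelopes this has been proved for many systems, from semilinear wave equations \cite{KSM} to water waves \cite{TW}; see the book \cite{SU}, and \cite{ST} for some non-decaying envelopes. For the cubic Klein-Gordon equation, S.~Hong and Y.~Hong \cite{HH} reached envelopes that are asymptotically only in $L^2(\R)$, on a short interval of the slow time.

The purpose of this article is to prove the approximation for \emph{typical} states of the field, namely those of thermal equilibrium. Such states have no wave packet structure. All frequencies are excited, the energy is infinite, and the envelope is white noise. In particular the envelope lies outside the range $H^s$, $s>-\frac12$, in which the NLS is well-posed \cite{HKV}.

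We consider the nonlinear Klein-Gordon equation (NLKG)
\begin{equation}\label{NLKG}
\partial_s^2u-\partial_y^2u+f(u)=0,\qquad u=u(s,y):\R\times\R\to\R,
\end{equation}
and reserve $(t,x)$ for the slow variables. Throughout, we assume that
\begin{equation}\tag{\textbf{H1}}
f\text{ is an odd polynomial},\qquad f(u)=u+\mu u^3+O(u^5),\qquad\mu=\pm1,
\end{equation}
and
\begin{equation}\tag{\textbf{H2}}
\inf_{u\in\R} f'(u)>0.
\end{equation}
The basic examples are $f(u)=u+u^3$ and $f(u)=u-u^3+u^5$. Let $F(u)=\int_0^uf$. Let $u_\e$ be the solution whose data are distributed according to the Gibbs measure at temperature $\frac43\e$, formally proportional to
\begin{equation}\label{Gibbs}
\exp\Big(-\frac{3}{4\e}\int_\R\Big\{\frac12(\partial_su)^2+\frac12(\partial_yu)^2+F(u)\Big\}dy\Big).
\end{equation}
Given any wave number $k\in\R$, we set
$$\omega=\langle k\rangle=\sqrt{1+k^2},\qquad c_\e=\frac k\omega-\frac{\mu k\e}{\omega^3},\qquad t=\frac{\e^2s}{2\omega^3},\qquad x=\e(y-c_\e s),$$
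and define the envelope
\begin{equation}\label{envelope}
q_\e(t,x)=\frac{\sqrt6}{4\e}e^{-i(ky-\omega s)}(\omega u_\e+i\partial_su_\e)(s,y).
\end{equation}
With these constants, the multiple scale expansion predicts the NLS in the form
\begin{equation}\label{NLS}
i\partial_tq+\partial_x^2q-2\mu|q|^2q=0.
\end{equation}

\begin{remark}
$(i)$ A temperature of order $\e$ is the one at which the envelope is of order one. The factor $\frac43$ is a normalization, since $\e$ can be chosen in terms of the temperature.\\
$(ii)$ To first order, $c_\e$ is the group velocity for the thermally corrected squared mass $1+3\mu\E u_\e^2$. The correction moves the envelope by a distance of order one.
\end{remark}

Let $\mathcal X$ be the space of distributional derivatives of continuous functions $\R\to\C$, with the seminorms $\|q\|_{(L)}=\sup_{|x|\le L}|\int_0^xq|$. \emph{White noise} is the derivative of a two-sided complex Brownian motion $W$ with $\E|W(x)|^2=|x|$. We compare paths in $\mathcal Y=C(\R;\mathcal X/U(1))$, whose topology is given by
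$$\mathrm{dist}_L(q,\tilde q)=\sup_{|t|\le L}\inf_{\theta\in\R}\|q(t)-e^{i\theta}\tilde q(t)\|_{(L)},\qquad L>0.$$
A \emph{white noise solution} of \eqref{NLS} is a continuous $\mathcal X$-valued process that is white noise at each time and satisfies the Lax formulation of \eqref{NLS} given in Definition \ref{def}. For smooth functions this formulation is equivalent to \eqref{NLS} up to a time-dependent phase.

Our first main result is the following.

\begin{theorem}[NLS approximation in thermal equilibrium]\label{main}
For $\mu=\pm1$ there is a Borel map $\Phi:\mathcal X\to\mathcal Y$, depending only on $\mu$, with the following properties.\\
$(i)$ White noise solutions of \eqref{NLS} exist, and each of them satisfies $q=\Phi(q(0))$ in $\mathcal Y$ almost surely.\\
$(ii)$ Assume \textup{\textbf{(H1)}-\textbf{(H2)}} and let $k\in\R$. Then $q_\e(0)$ converges in law to white noise. If the data are realized on one probability space so that $q_\e(0)\to q_0$ in probability in $\mathcal X$, then for every $L>0$,
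\begin{equation}\label{conv}
\lim_{\e\to0}\mathrm{dist}_L\big(q_\e,\Phi(q_0)\big)=0\quad\text{in probability}.
\end{equation}
\end{theorem}

\begin{remark}
$(i)$ Such a realization exists along every sequence $\e\to0$, by Skorokhod's theorem. Thus $(q_\e(0),q_\e)$ converges in law to $(q_0,\Phi(q_0))$. The limit depends neither on $k$ nor on the higher coefficients of $f$.\\
$(ii)$ Envelopes at distinct wave numbers converge to independent copies of this process (see Remark \ref{indep}).\\
$(iii)$ The time $\e^{-2}$ is the kinetic time of the thermal field. For a lattice NLS in dimensions $d\ge4$, equilibrium correlations on the corresponding scale follow kinetic theory \cite{LS}. For \eqref{NLKG}, Theorem \ref{main} shows that on this scale each envelope evolves, modulo its phase, by an autonomous deterministic law.
\end{remark}

\begin{remark}[Earlier work on white noise]
White noise is invariant for the Korteweg-de Vries equation on the circle \cite{QV} and on the line \cite{KMV}. For the cubic NLS, evidence for its invariance was given in \cite{OQV}, a lattice analogue was proved in \cite{AKV}, and the problem on the circle is treated in the recent preprint \cite{circle}. We know of no published construction on the line, so Theorem \ref{main} $(i)$ is proved here from scratch. Weak universality for wave equations with random data is known when the limit equation can be solved perturbatively \cite{OT,STX}. To our knowledge, Theorem \ref{main} $(ii)$ is the first derivation of the NLS with white noise data from a non-integrable Hamiltonian equation.
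\end{remark}

The next theorem concerns states out of equilibrium.

\begin{theorem}[NLS approximation on a thermal background]\label{main2}
In the setting of Theorem \ref{main} $(ii)$, add to the Gibbs data a deterministic pair $(h_\e^0,h_\e^1)$ with
$$\|h_\e^0\|_{H^1(\R)}^2+\|h_\e^1\|_{L^2(\R)}^2\lesssim\e.$$
Suppose that the envelope \eqref{envelope} of this pair converges in $\mathcal X$ to $\psi_0\in L^2(\R)$. Then the envelope $q_\e'$ of the resulting solution of \eqref{NLKG} satisfies, for every $L>0$,
$$\lim_{\e\to0}\mathrm{dist}_L\big(q_\e',\Phi(q_0+\psi_0)\big)=0\quad\text{in probability}.$$
\end{theorem}

\begin{remark}
By the Cameron-Martin theorem, $\Phi(q_0+\psi_0)$ does not depend on the version of $\Phi$. The size condition is the energy class bound of \cite{HH}, but no frequency localization is imposed. For example, if $A\in H^1(\R)$, the wave packet $h^0_\e=\e A(\e y)e^{iky}+c.c.$, $h^1_\e=-i\omega\e A(\e y)e^{iky}+c.c.$ has $\psi_0=\sqrt{3/2}\,\omega A$.
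\end{remark}

The usual proofs of the NLS approximation estimate the difference of two solutions. No such estimate is available at the regularity of white noise, and we argue by compactness and uniqueness. The proof has three ingredients.

First, we use the Lax pair of the sinh-Gordon or sine-Gordon equation as an approximate Lax pair for \eqref{NLKG}. An integrable neighbor was used in a similar spirit for thermal FPUT chains in \cite{GMMP}. We only follow products of two eigenfunctions, as in the gauge equivalence of the NLS with the Heisenberg model \cite{ZT}. The singular terms $|q|^2$ and $\partial_xq$ cancel in the equations for these products, and what remains can be estimated at one time using invariance of the Gibbs measure.

Secondly, the curvature of the approximate Lax pair is not small. In the slow variables it is as large as the envelope itself. We tune the mass of the integrable model so that the curvature is orthogonal to the first Wiener chaos. Dispersion then makes its time averages small. This is a deterministic counterpart of the Boltzmann-Gibbs principle \cite{KL}.

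Lastly, we prove uniqueness for the limit equation by Liouville's theorem. The quotient of the fundamental matrices of two solutions is entire in the spectral parameter, and we bound it using the Weyl solutions of the random Zakharov-Shabat operator. For the use of Weyl functions with non-decaying deterministic data, see \cite{Sak,KWXZ}.

\begin{remark}
We do not describe the phase removed in \eqref{conv}; formally it comes from the divergent, spatially constant part of $|q|^2$. The argument gives no rate of convergence, and it does not address the approximation of $\Phi$ by NLS solutions with mollified data.
\end{remark}

\subsection{Organization of the paper}
Section \ref{sec2} rewrites both equations in terms of Lax pairs. Section \ref{sec3} studies the linear spectral problem at a fixed time, and Section \ref{sec4} proves uniqueness for the NLS. Sections \ref{sec5} and \ref{sec6} contain the equicontinuity of the envelope and the remainder estimate. The main results are proved in Section \ref{sec7}.

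\section{Reformulation of the problem}\label{sec2}

We write $|\cdot|$ for the operator norm, and for $a\in\C$ we set
$$J=\begin{pmatrix}i&0\\0&-i\end{pmatrix},\qquad E(a)=\begin{pmatrix}0&a\\ \mu\bar a&0\end{pmatrix},\qquad\Sigma=\begin{pmatrix}-\mu&0\\0&1\end{pmatrix}.$$
Then
\begin{equation}\label{alg}
JE(a)=-E(a)J=E(ia),\qquad E(a)E(b)=\mu\re(a\bar b)I+\mu\im(a\bar b)J.
\end{equation}
The matrices $J,E(1),E(i)$ span the Lie algebra of
$$G=\{A\in SL_2(\C):A^{-1}=\Sigma A^*\Sigma\},$$
which is $SU(1,1)$ if $\mu=1$ and $SU(2)$ if $\mu=-1$. Recall that $|A^{-1}|=|A|\ge1$ on $SL_2(\C)$.

\subsection{The NLS with white noise data}
The Zakharov-Shabat pair (see \cite{FT})
$$U_z=zJ+E(q),\qquad V_z=-(2z^2+\mu|q|^2)J+E(i\partial_xq-2zq),\qquad z\in\C,$$
satisfies
\begin{equation}\label{zs}
\partial_tU_z-\partial_xV_z+[U_z,V_z]=E(\partial_tq-i\partial_x^2q+2i\mu|q|^2q).
\end{equation}
If $q=W'$ is white noise, $V_z$ is undefined. However, the difference
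$$V_z-V_{\bar z}=-2(z-\bar z)\{(z+\bar z)J+E(q)\}$$
makes sense. So does the transfer matrix $T_z(x,a)$, the solution of the Stratonovich equation $dT=\{zJ\,dx+E(\circ dW)\}T$ with $T_z(a,a)=I$. In It\^o form,
\begin{equation}\label{ito}
dT_z=\{E(dW)+C_z\,dx\}T_z,\qquad C_z=zJ+\tfrac\mu2I.
\end{equation}
The It\^o and Stratonovich versions of $\int T_{\bar z}^{-1}E(dW)T_z$ agree, because the two correction terms cancel. This integral is the limit in probability of its left, and also of its right, Riemann sums.

\begin{definition}\label{def}
A continuous $\mathcal X$-valued process $q$ is a \emph{white noise solution} of \eqref{NLS} if each $q(t)$ is white noise and there is a random continuous $SL_2(\C)$-valued function $\Psi_z(t,x)$ with the following properties. It is entire in $z$, $\Psi_z(0,0)=I$, and $\Psi_{\bar z}^{-1}=\Sigma\Psi_z^*\Sigma$. For all $t$, $z$ and $a<b$, almost surely,
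\begin{align}
\Psi_z(t,b)&=T_z(t;b,a)\Psi_z(t,a),\label{L1}\\
\int_a^b\Psi_{\bar z}^{-1}\Psi_z\,dx\,\Big|_0^t&=\int_0^t\int_a^b\Psi_{\bar z}^{-1}(V_z-V_{\bar z})\Psi_z\,dx\,dt'.\label{L2}
\end{align}
Here $T_z(t;\cdot,\cdot)$ is the transfer matrix of $q(t)$. The inner integral is defined by taking out the constant factors $\Psi_{\bar z}(t',a)^{-1}$ and $\Psi_z(t',a)$.
\end{definition}

\begin{lemma}[Consistency]
A smooth function $q$ admits a smooth $\Psi$ as above if and only if $e^{-2i\theta(t)}q$ solves \eqref{NLS} for some smooth real function $\theta$.
\end{lemma}

\begin{proof}
Let $D_z=(\partial_t\Psi_z)\Psi_z^{-1}-V_z$. Then \eqref{L2} says that $D_z=D_{\bar z}$. Since $D_z$ is entire, it is independent of $z$, and it lies in the Lie algebra of $G$. Compatibility with $\partial_x\Psi_z=U_z\Psi_z$ says that \eqref{zs} equals $\partial_xD-[U_z,D]$. The coefficient of $z$ gives $D=\gamma J$ with $\gamma$ real, and the diagonal part gives $\partial_x\gamma=0$. The off-diagonal part is the claim, with $\theta'=\gamma$. Conversely, for such $q$ the pair $(U_z,V_z+\theta'J)$ is compatible and defines $\Psi$.
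\end{proof}

\subsection{The Gibbs measure}
Write $u_\e=\sqrt{4\e/3}\,\phi$. Then
$$\phi_{ss}-\phi_{yy}+f_\e(\phi)=0,\qquad f_\e(\phi)=\phi+O(\e\langle\phi\rangle^C).$$
Let $F_\e=\int_0^\phi f_\e$, let $\mathsf g_\e>0$ be the ground state of $-\frac12\partial_\phi^2+F_\e$, and put $b_\e=\mathsf g_\e'/\mathsf g_\e$. The meaning of \eqref{Gibbs} is that $\phi(0,\cdot)$ is the stationary diffusion with generator $\frac12\partial_\phi^2+b_\e\partial_\phi$, and $\phi_s(0,\cdot)$ is an independent real white noise.

We use the following result of McKean and Vaninsky \cite{MV}. For almost all such data, d'Alembert's integral equation has a unique global continuous solution, and its law is invariant under translations of $s$ and $y$. The statement on the line follows from the periodic one and the thermodynamic limit by finite speed of propagation.

The 1-form $\varpi=\phi_s\,dy+\phi_y\,ds$ equals $\pm d\phi$ on null lines, and $d\varpi=-f_\e(\phi)\,ds\wedge dy$. Join the endpoints of a segment $\ell$ to a line $s=\mathrm{const}$ by parallel null segments. Stokes' formula then expresses $\int_\ell\varpi$ through four values of $\phi$, an integral of $\phi_s$ on that line, and an area integral of $f_\e(\phi)$. This defines $\int_\ell\varpi$ for our rough solutions, as a continuous function of the endpoints.

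\begin{lemma}\label{gibbs}
$(i)$ Uniformly for small $\e$, $\phi$ has bounded moments of all orders, the diffusion has a spectral gap, and $|b_\e(\phi)+\phi|\lesssim\e\langle\phi\rangle^C$.\\
$(ii)$ Given $\eta>0$, let $\Omega_\e$ be the event that, in the square $|s|,|y|\le\e^{-3}$, we have $|\phi|\le\e^{-\eta}$ and $|\int_\ell\varpi|\le\e^{-\eta}$ for all segments $\ell$ of length at most one. Then $\PP(\Omega_\e)\to1$.
\end{lemma}

\begin{proof}
By \textbf{(H2)}, $F_\e''\ge c^2$ for some $c>0$. Hence $\mathsf g_\e e^{c\phi^2/2}$ is log-concave \cite[Theorem 6.1]{BL}, that is, $b_\e'\le-c$. This gives the gap and, as $b_\e$ is odd, Gaussian tails. By the variational principle the ground state energy is $\frac12+O(\e)$. Integrating the derivative of the Wronskian of $\mathsf g_\e$ and $e^{-\phi^2/2}$, we obtain for $\phi\ge0$
$$|b_\e(\phi)+\phi|\,\mathsf g_\e(\phi)e^{-\phi^2/2}\lesssim\e\int_\phi^\infty\langle r\rangle^C\mathsf g_\e(r)e^{-r^2/2}dr.$$
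Since $\mathsf g_\e$ decreases on $[0,\infty)$, this proves $(i)$. By the formulas of d'Alembert and Stokes and by stationarity, the suprema of $|\phi|$ and $|\int_\ell\varpi|$ over any square of side two have bounded moments of all orders. A union bound gives $(ii)$.
\end{proof}

We fix $\eta$ so small that each error $O(\e^{1/2}\langle\phi\rangle^C)$ below is $O(\e^{1/3})$ when $|\phi|\le\e^{-\eta}$. We write $\xi=O_*(a)$ if $\|\xi\mathbf 1_{\Omega_\e}\|_{L^p(\PP)}\le C_pa$ for all $p<\infty$ and all small $\e$. Outside Section \ref{sec4}, the variables $t,x$ and the spectral parameters $z,\zeta$ are bounded by an arbitrary fixed $L$, on which constants may depend.

\subsection{An approximate Lax pair for the NLKG}
Let $w=\sqrt6u_\e=\sqrt{8\e}\,\phi$. Put $(\mathsf c,\mathsf s)=(\cosh\frac w2,\sinh\frac w2)$ if $\mu=1$, and $(\mathsf c,\mathsf s)=(\cos\frac w2,\sin\frac w2)$ if $\mu=-1$. The sinh-Gordon or sine-Gordon pair with mass $m$ and rapidity $\sigma$ is (see \cite{FT})
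$$\begin{aligned}
\mathsf U&=\tfrac m2\{\mathsf c\sinh\sigma\,J+\mathsf s\cosh\sigma\,E(1)\}+\tfrac14w_sE(i),\\
\mathsf V&=-\tfrac m2\{\mathsf c\cosh\sigma\,J+\mathsf s\sinh\sigma\,E(1)\}+\tfrac14w_yE(i).
\end{aligned}$$
By \eqref{alg} and \eqref{NLKG},
$$\mathsf U_s-\mathsf V_y+[\mathsf U,\mathsf V]=\tfrac14(w_{ss}-w_{yy}+2m^2\mathsf{cs})E(i)=\tfrac14\big(2m^2\mathsf{cs}-\sqrt6f(w/\sqrt6)\big)E(i).$$
By \textbf{(H1)}, $2\mathsf{cs}-\sqrt6f(w/\sqrt6)=\nu w^5+O(w^7)$ for some $\nu\in\R$. We choose
$$m^2=1-240\nu\e^2,\qquad\sigma=\sinh^{-1}k+\frac{2\e z}{\omega}.$$
Let $\alpha$ be uniform on $[0,2\pi]$ and independent of the data, and let $\Theta=ky-\omega s+\alpha$. After removing the carrier wave, the pair in the slow variables is
$$\begin{aligned}
U^\e_z&=\e^{-1}e^{-\Theta J/2}\big(\mathsf U-\tfrac k2J\big)e^{\Theta J/2},\\
V^\e_z&=2\omega^3\e^{-2}e^{-\Theta J/2}\big(\mathsf V+c_\e\mathsf U-\tfrac{c_\e k-\omega}2J\big)e^{\Theta J/2}.
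\end{aligned}$$
We introduce the three fields
$$g_\pm=(2\e)^{-1/2}e^{-i\Theta}(\omega\phi\pm i\phi_s),\qquad g_0=i\e^{-1/2}e^{-i\Theta}P(\phi),$$
where $P(\phi)=\frac12 8^{5/2}\nu\omega^3(\phi^5-\frac{15}4\phi)$, and we set $W(t,x)=\int_0^xg_+$. Note that $g_+=e^{-i\alpha}q_\e$. Let $\av$ denote the mean for the centered Gaussian law of variance $\frac12$. The mass $m$ was chosen so that
\begin{equation}\label{orth}
\av(\phi P)=0.
\end{equation}

Define $X$ and $Y$ by $U^\e_z-U^\e_\zeta=(z-\zeta)X$ and $V^\e_z-V^\e_\zeta=(z-\zeta)Y$. The curvature $\mathcal F=\partial_tU^\e-\partial_xV^\e+[U^\e,V^\e]$ is independent of $z$. We have
$$\omega\cosh\sigma-k\sinh\sigma=\cosh\tfrac{2\e z}\omega,\qquad\omega\sinh\sigma-k\cosh\sigma=\sinh\tfrac{2\e z}\omega.$$
Thus Taylor's theorem gives, wherever $|\phi|\le\e^{-\eta}$,
\begin{equation}\label{exp}
\begin{aligned}
U^\e_z&=(z+\tfrac{\mu k}2\phi^2)J+E(g_+)+O(\e^{1/3}),&X&=J+O(\e^{1/3}),\\
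Y&=-2\{(z+\zeta+\mu k)J+E(g_++g_-)\}+O(\e^{1/3}),\quad&\mathcal F&=E(g_0)+O(\e^{1/3}).
\end{aligned}
\end{equation}
No derivative of $\phi$ occurs in $X$, $Y$, $\mathcal F$ or the errors. With $\mathsf j=(2\e)^{-1/2}e^{-i\Theta}(i\phi_y-k\phi)$, the NLKG also gives
\begin{equation}\label{gpm}
\partial_sg_+=\partial_y\mathsf j+O(\e^{1/2}\langle\phi\rangle^C),\qquad\partial_sg_-=2i\omega g_--\partial_y\mathsf j+O(\e^{1/2}\langle\phi\rangle^C).
\end{equation}

\subsection{Equations for products of eigenfunctions}
Suppressing $\e$, let $T_z(t;x,a)$ be the transfer matrix of $U_z^\e(t,\cdot)$, and write $T_z=T_z(t;x,0)$. Let $M_z(t)$ solve $\partial_tM_z=V_z^\e(t,0)M_z$ with $M_z(0)=I$, and set $\Psi_z=T_zM_z$.

Before the rotation, these linear equations have the form $d\Psi=(A\,dr+E(i)\,dp)\Psi$, where $A$ and $p=\sqrt{\e/2}\int\varpi$ are continuous. We solve them by substituting $\Psi=e^{pE(i)}\Psi'$. For $T_z$ this gives the Stratonovich solution. The function $\Psi_z$ is continuous, unimodular and entire in $z$, and $\Psi_{\bar z}^{-1}=\Sigma\Psi_z^*\Sigma$. If the data are mollified, then $\phi$, $p$ and $\Psi$ converge locally uniformly. It therefore suffices to check the following identities for smooth solutions.

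The function $\partial_t\Psi_z-V_z^\e\Psi_z$ vanishes at $x=0$, and $\partial_x-U^\e_z$ maps it to $\mathcal F\Psi_z$. Hence
\begin{equation}\label{time}
\partial_t\Psi_z=(V^\e_z+T_zR_zT_z^{-1})\Psi_z,\qquad R_z(t,x)=\int_0^xT_z^{-1}\mathcal FT_z\,dx'.
\end{equation}
Write $\widehat D=T_\zeta^{-1}DT_z$ for any matrix $D$. Then
\begin{align}
\partial_t(M_\zeta^{-1}\widehat IM_z)&=M_\zeta^{-1}\big\{(z-\zeta)\widehat Y+\widehat IR_z-R_\zeta\widehat I\big\}M_z,\label{I}\\
\partial_t(M_\zeta^{-1}\widehat XM_z)&=M_\zeta^{-1}\big\{\partial_x\widehat Y+\widehat XR_z-R_\zeta\widehat X\big\}M_z.\label{II}
\end{align}
Indeed, \eqref{I} follows from \eqref{time}. We get \eqref{II} by differentiating \eqref{I} in $x$ and using $\partial_x\widehat I=(z-\zeta)\widehat X$ and $\widehat I\,\partial_xR_z=(\partial_xR_\zeta)\widehat I$.

\section{Linear spectral problem at a fixed time}\label{sec3}

In this section $t$ is fixed, and all estimates are uniform in $t$. We consider grids $x_0<\dots<x_n$ in $[-L,L]$ of spacing $h\in[\e^{1/5},1]$. We write $T^j=T_z(x_{j+1},x_j)$ and $\Delta_jW=W(x_{j+1})-W(x_j)$.

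\begin{lemma}[Convergence of the transfer matrix]\label{static}
The process $W$ converges in law to complex Brownian motion, and $\sup_x(|T_z|+|W|)=O_*(1)$. For $0<\ell\le1$,
\begin{equation}\label{holder}
\sup_{|x-x'|\le\ell}\big(|T_z(x',x)-I|+|W(x')-W(x)|\big)=O_*(\ell^{1/3}+\e^{1/3}).
\end{equation}
Moreover, with later factors to the left,
\begin{align}
T_z(x_n,x_0)&=\prod_{j<n}\big(I+E(\Delta_jW)+hC_z\big)+O_*(h^{1/2}),\label{euler}\\
\prod_{j<n}T^j_{11}&=e^{(iz+\mu/2)nh}+O_*(h^{1/2}),\label{diag}\\
\sum_{j<n}T^j_{12}&=W(x_n)-W(x_0)+O_*(h^{1/2}).\label{off}
\end{align}
The same estimates hold, with $\e=0$, for the transfer matrix \eqref{ito} of white noise.
\end{lemma}

\begin{proof}
We use the corrector method of \cite{PSV}. Condition on $\alpha$. By invariance of the Gibbs measure, there are independent real Brownian motions $B_1,B_2$ such that, on our time slice,
$$d\phi=\e^{-1}b_\e(\phi)dx+\e^{-1/2}dB_1,\qquad\phi_s\,dx=\e^{1/2}dB_2,\qquad d\Theta=\e^{-1}k\,dx.$$
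We start at $x=-L$ and work up to the first point where $|\phi|>\e^{-\eta}$. Beyond that point we set all error terms to zero, which changes nothing on $\Omega_\e$. The symbol $\mathfrak e$ denotes a differential $e_0dx+e_1dB_1+e_2dB_2$ with adapted coefficients of size $O(\e^{1/3})$.

Let $\mathcal L_0=\frac12\partial_\phi^2-\phi\partial_\phi$. For an odd complex polynomial $p$, let $\tilde p$ be the odd polynomial with $(ik-\mathcal L_0)\tilde p=p$. By It\^o's formula and Lemma \ref{gibbs},
\begin{equation}\label{corr}
\e^{-1/2}e^{-i\Theta}p\,dx=e^{-i\Theta}\tilde p'\,dB_1-d(\e^{1/2}e^{-i\Theta}\tilde p)+\mathfrak e.
\end{equation}
For $p=\omega\phi$ we have $\tilde p=\lambda\phi$, where $\lambda=(1-ik)/\omega$ has modulus one. Thus, up to $O(\e^{1/3})$, the increments of $W$ are those of the Gaussian martingale
\begin{equation}\label{Z}
dZ=2^{-1/2}e^{-i\Theta}(\lambda\,dB_1+i\,dB_2).
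\end{equation}
We have $d\langle Z,\bar Z\rangle=dx$ and $d\langle Z,Z\rangle=\frac12(\lambda^2-1)e^{-2i\Theta}dx$. The latter integrates to $O(\e)$ if $k\neq0$, and it vanishes if $k=0$. This proves the assertions on $W$.

Let $A=E(e^{-i\Theta}\omega\phi/\sqrt2)$ and $\tilde A=E(e^{-i\Theta}\lambda\phi/\sqrt2)$. By \eqref{exp}, $T=T_z(x,-L)$ solves the It\^o equation
\begin{equation}\label{Teq}
dT=\Big\{\e^{-1/2}A\,dx+E\big(\tfrac{i}{\sqrt2}e^{-i\Theta}\big)dB_2+\big(zJ+\tfrac{\mu k}2\phi^2J+\tfrac\mu4I\big)dx+\mathfrak e\Big\}T.
\end{equation}
By \eqref{alg}, $\tilde AA=\frac\mu2\phi^2(I-kJ)$. Also $\mathcal L_0\phi^2=1-2\phi^2$. It follows that
$$\tilde T=\big(I+\e^{1/2}\tilde A+\tfrac{\mu\e}4\phi^2I\big)T=(I+O(\e^{1/3}))T$$
satisfies
$$d\tilde T=\{E(dZ)+C_z\,dx+\mathfrak e\}\tilde T.$$
This equation has bounded coefficients. The moment bound and \eqref{holder} follow from the Burkholder-Davis-Gundy inequality and Kolmogorov's criterion.

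Iterating the equation once on $[x_j,x_{j+1}]$, and using $\e^{1/3}\le h^{3/2}$, we get
$$T^j=I+E(\Delta_jZ)+hC_z+\xi_j+\xi_j'.$$
Conditionally on the past, $\xi_j$ is centered and is $O(h)$ in every $L^p$, while $\xi'_j$ is $O(h^{3/2})$. Also $\Delta_jW-\Delta_jZ=O(h^{3/2})$. Burkholder's inequality and the discrete Gronwall lemma now give \eqref{euler}-\eqref{off}. For white noise, the same argument applies with $Z=W$ and $\mathfrak e=0$.
\end{proof}

\begin{remark}\label{indep}
For $k\neq k'$, the martingales \eqref{Z} at $t=0$ are jointly Gaussian. Their cross variations oscillate, except for $\langle Z_k,Z_{-k}\rangle$, which vanishes because $\lambda_k\lambda_{-k}=1$. So the limiting white noises are independent. By Theorem \ref{main}, so are the limiting flows.
\end{remark}

\begin{lemma}[Oscillatory integrals]\label{osc}
Let $g=\e^{-1/2}e^{-i\Theta}p(\phi)$ with $p$ an odd complex polynomial. Then $\sup_x|\int_0^x\widehat{E(g)}|=O_*(1)$, and
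$$\int_{x_0}^{x_n}\widehat{E(g)}\,dx=\sum_{j<n}T_\zeta(x_j)^{-1}E\Big(\int_{x_j}^{x_{j+1}}g\Big)T_z(x_j)+d_p\int_{x_0}^{x_n}\widehat J\,dx+O_*(h^{1/2}),$$
where $d_p=\sqrt2\mu\omega\im\frac{\av(\phi p)}{1+ik}$. In particular, $d_p=-\mu k$ for $g=g_++g_-$, and $d_p=0$ for $g=g_0$.
\end{lemma}

\begin{proof}
We may take $-L$ as the base point of $T_z$ and $T_\zeta$, since this changes them by constant factors of size $O_*(1)$. Apply It\^o's formula to $\e^{1/2}T_\zeta^{-1}E(e^{-i\Theta}\tilde p)T_z$, using \eqref{corr} and \eqref{Teq}. The middle factor has no cross variation with the others, because $B_1$ and $B_2$ are independent. Uniformly in the endpoints, we obtain
$$\int\widehat{E(g)}\,dx=\int T_\zeta^{-1}E(e^{-i\Theta}\tilde p')T_z\,dB_1+\int T_\zeta^{-1}[E(e^{-i\Theta}\tilde p),A]T_z\,dx+O_*(\e^{1/3}).$$
By \eqref{alg}, the commutator equals $p_1(\phi)J$ with $p_1=\sqrt2\mu\omega\im(\phi\tilde p)$, and $\av p_1=d_p$. Let $p_2$ be a polynomial with $-\mathcal L_0p_2=p_1-d_p$. It\^o's formula for $\e p_2\widehat J$ replaces $p_1$ by $d_p$, with an error $O_*(\e^{1/3})$. This proves the first bound.

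Next we freeze $T_\zeta$ and $T_z$ at the points $x_j$ in the martingale term. By the Burkholder-Davis-Gundy inequality this costs $O_*(h^{1/2})$. Finally we apply \eqref{corr} on each grid interval, at a total cost $O_*(\e^{1/3}/h)=O_*(h^{1/2})$. The two values of $d_p$ come from $p=\sqrt2\omega\phi$ and from \eqref{orth}.
\end{proof}

All quantities in these two lemmas are entire in $z$ and $\zeta$. By Cauchy's formula, the estimates therefore hold for their suprema over $|z|,|\zeta|\le L$. In particular, by \eqref{exp},
\begin{equation}\label{Lam}
\sup_{x,z,\zeta}\Big(|T_z|+|R_z|+\Big|\int_0^x\widehat Y\Big|\Big)=O_*(1).
\end{equation}

\section{Uniqueness for the NLS with white noise data}\label{sec4}

This section concerns the limit equation only, and $z$ is now unbounded.

\begin{proposition}[Uniqueness]\label{unique}
Let $q^1,q^2$ be white noise solutions on the same probability space with $q^1(0)=q^2(0)$. Then $q^1=q^2$ in $\mathcal Y$ almost surely.
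\end{proposition}

Let $\kappa=\im z>0$. For $\psi=\Psi_zv$ with $v\in\C^2$, we put
$$Q=\psi^*\Sigma\psi=|\psi_2|^2-\mu|\psi_1|^2,\qquad S=|\psi_2|^2+\mu|\psi_1|^2,\qquad\mathcal J=\im(\bar\psi_1\psi_2q).$$
Equations \eqref{L1} and \eqref{L2} give, almost surely and for all $v$ at once,
\begin{equation}\label{Q}
\partial_xQ=2\kappa S,\qquad(\partial_t+4\re z\,\partial_x)Q=-8\mu\kappa\mathcal J.
\end{equation}
The first identity holds for all $t$, by continuity. The second holds in distributions, and $\mathcal J$ is the $x$-derivative of a function that is locally in $L^1_tC_x$. Differentiating it in $x$, we also get
\begin{equation}\label{S}
(\partial_t+4\re z\,\partial_x)S=-4\mu\,\partial_x\mathcal J.
\end{equation}

\begin{lemma}[Growth in a strip]\label{strip}
For $0<\kappa\le\kappa_0$ and all $t,x\in\R$,
$$\E\log|\Psi_z(t,x)\Psi_z(0,x)^{-1}|\lesssim_{\kappa_0}\langle t\rangle\langle z\rangle.$$
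\end{lemma}

\begin{proof}
Let $\chi\ge0$ be a smooth function of integral one supported in $(0,1)$, and put $\mathcal P(t)=\int\chi(x'-x)|\psi(t,x')|^2dx'$. One of $Q$ and $S$ equals $|\psi|^2$. Hence \eqref{Q} or \eqref{S} yields
$$\Lambda(t)^{-1}|\psi(t,x)|^2\le\mathcal P(t)\le\Lambda(t)|\psi(t,x)|^2,\qquad|\mathcal P'(t)|\le\langle z\rangle\Lambda(t)|\psi(t,x)|^2.$$
Here $\Lambda(t)\ge1$ does not depend on $v$. It is built from the transfer matrices of $q(t)$ on $[x,x+1]$ and from their stochastic integrals. Its moments are bounded uniformly in $t$, $x$ and $\re z$, because the term $(\re z)J$ in \eqref{ito} is skew-Hermitian. By Gronwall's inequality,
$$\log\frac{|\psi(t,x)|^2}{|\psi(0,x)|^2}\le\log\Lambda(t)+\log\Lambda(0)+\langle z\rangle\Big|\int_0^t\Lambda^2\Big|.$$
Now take the supremum over $v$ and then the expectation.
\end{proof}

\begin{lemma}[Weyl solutions]\label{weyl}
Let $q$ be white noise and $\kappa\ge1$. Almost surely, $\partial_x\psi=U_z\psi$ has a nonzero solution $\psi^\pm$ that tends to zero at $\pm\infty$, and every solution not proportional to $\psi^\pm$ tends to infinity there. The corresponding $Q^\pm$ does not vanish. At each $x$, the variables
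$$r^-=2|\psi_1^-|^2/|Q^-|,\qquad r^+=2|\psi_2^+|^2/|Q^+|$$
are independent. Their density is proportional to $e^{-2\kappa r}$ on $(0,r_*)$, where $r_*=\infty$ if $\mu=1$ and $r_*=2$ if $\mu=-1$. There is a number $\gamma=\gamma(\kappa)$ such that, with absolute constants,
\begin{align}
\big\|\log|Q^\pm(x')|-\log|Q^\pm(x)|\pm\gamma(x'-x)\big\|_{L^2(\PP)}&\lesssim1+\sqrt{|x'-x|/\kappa},\label{fluct}\\
\Big\|\int\chi\,\mathcal J^\pm/Q^\pm\Big\|_{L^2(\PP)}&\lesssim\kappa^{-1/2}\|\chi\|_{L^2},\qquad\chi\in C_c^\infty.\label{flux}
\end{align}
\end{lemma}

\begin{proof}
The map $\psi\mapsto(\psi_2,\psi_1)(-x)$ replaces $q$ by the white noise $-\mu\bar q(-x)$. So it suffices to treat $\psi^-$.

Consider an adapted solution with $Q>0$. Put $r=2|\psi_1|^2/Q$ and $a(r)=r(2+\mu r)$. Then $S/Q=1+\mu r$ and $4|\psi_1\psi_2|^2/Q^2=a(r)$. It\^o's formula gives
$$dS=(2\kappa Q+2\mu S)dx+4\mu\re(\bar\psi_1\psi_2\,dW).$$
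Hence $r$ is a diffusion on $(0,r_*)$ with generator
$$\mathcal L=a\partial_r^2+(a'-2\kappa a)\partial_r.$$
The endpoints are inaccessible, and the unique invariant law has the stated density. Its mean satisfies $\bar r\le\frac1{2\kappa}\le\frac12$. We have
$$\partial_x\log Q=2\kappa(1+\mu r),\qquad\gamma:=2\kappa(1+\mu\bar r)>0.$$
Starting $r$ from its invariant law and using $|\psi|^2\ge Q$, we see that the top Lyapunov exponent is positive.

The transfer matrices are unimodular, so Oseledets' theorem gives the asserted dichotomy. The line through $\psi^-(x)$ is stationary in $x$, and it depends only on the noise to the left of $x$. We have $Q^->0$: this is obvious if $\mu=-1$, and if $\mu=1$ it holds because $Q^-$ increases from zero. Therefore $r^-$ is the stationary diffusion above, and $r^-(x)$ is independent of $r^+(x)$.

The integral in \eqref{flux} does not depend on the normalization of $\psi^-$, so it is an It\^o integral. Since $\E a(r)\lesssim\kappa^{-1}$, \eqref{flux} follows.

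For \eqref{fluct}, we solve $\mathcal Lg=2\kappa(r-\bar r)$ with $g(0)=0$ by
$$a(r)g'(r)=2\kappa\int_0^r(\rho-\bar r)e^{2\kappa(r-\rho)}d\rho=-2\kappa\int_r^{r_*}(\rho-\bar r)e^{2\kappa(r-\rho)}d\rho.$$
For $r\le1/\kappa$, the first expression is $O(r)$. For $r\ge1/\kappa$, the second is $O(r\min\{1,\kappa(r_*-r)\})$. Thus $|g'|\lesssim1+\kappa\mathbf 1_{r\ge1}$, and so $\E g^2\lesssim1$ and $\E\,ag'^2\lesssim\kappa^{-1}$. It\^o's formula for $g(r^-)$ now gives \eqref{fluct}.
\end{proof}

The next lemma is the key step. It determines the growth in time of the Weyl solutions up to a factor that stays bounded, in probability, as $z\to\infty$ along nonreal rays.

\begin{lemma}[Evolution of the Weyl solutions]\label{evol}
Let $q$ be a white noise solution and $\kappa\ge1$. Choose $v^\pm$ so that $\psi^\pm=\Psi_zv^\pm$ are the Weyl solutions at time zero. Then for each $t$, almost surely, $\psi^\pm(t,\cdot)$ are the Weyl solutions of $q(t)$, and
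$$\big\|\log|Q^\pm(t,x)|-\log|Q^\pm(0,x)|\mp4\gamma t\re z\big\|_{L^2(\PP)}\lesssim\langle t\rangle\sqrt{|z|/\kappa}.$$
\end{lemma}

\begin{proof}
We treat $\psi^-$; the other case is symmetric. The bound of Lemma \ref{strip} is uniform in $x$. Hence $\psi^-(t,x)\to0$ in probability as $x\to-\infty$, and the first claim follows from the dichotomy.

In particular, $Q^->0$ at all rational times. If $\mu=1$, it follows that $Q^-\ge0$ everywhere, and then $Q^->0$ because $Q^-$ is strictly increasing in $x$. If $\mu=-1$, positivity is automatic.

Since $Q^-\in C_tC^1_x$, we may mollify \eqref{Q} in $x$, apply the chain rule and pass to the limit. This gives
$$(\partial_t+4\re z\,\partial_x)\log Q^-=-8\mu\kappa\,\mathcal J^-/Q^-.$$
With $\chi$ as in Lemma \ref{strip}, we average over a moving interval of length $\kappa$:
$$\mathcal A(t)=\int\frac1\kappa\chi\Big(\frac{x'-x-4t\re z}\kappa\Big)\log Q^-(t,x')\,dx'.$$
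By \eqref{flux}, $\|\mathcal A'(t)\|_{L^2(\PP)}\lesssim\kappa\cdot\kappa^{-1/2}\cdot\kappa^{-1/2}=1$. By \eqref{fluct},
$$\mathcal A(t)=\log Q^-(t,x)+\gamma\Big(4t\re z+\kappa\int x'\chi(x')dx'\Big)+O_{L^2(\PP)}\big(1+\sqrt{|tz|/\kappa}\big).$$
Subtracting the same formula at time zero proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{unique}]
Fix $(t,x)$ and consider the random entire function
$$K(z)=\Psi^1_z(t,x)\Psi_z^2(t,x)^{-1}.$$
It satisfies $|K(\bar z)|=|K(z)|\ge1$. Since $\Psi^1(0,\cdot)=\Psi^2(0,\cdot)$, Lemma \ref{strip} gives
\begin{equation}\label{K1}
\E\log|K(z)|\lesssim_t\langle z\rangle\qquad(0<|\im z|\le1).
\end{equation}

Now let $\kappa\ge1$. The vectors $v^\pm$ are the same for both solutions. For either solution, let $\mathcal E$ be the matrix with columns $e^\pm=\psi^\pm/|Q^\pm|^{1/2}$ at $(t,x)$. Then $|e^\pm|^2\le1+r^\pm$, and
$$|e^+||e^-||\det\mathcal E|\ge\big||e_1^+e_2^-|^2-|e_2^+e_1^-|^2\big|=\big|1+\tfrac\mu2(r^++r^-)\big|.$$
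The density of $r^++r^-$ on $[1,\infty)$ is bounded uniformly in $\kappa$. Therefore $\E\log^+|\mathcal E^{\pm1}|\lesssim1$.

We have $K=\mathcal E_1D\mathcal E_2^{-1}$, where $D$ is diagonal with entries $|Q_1^\pm/Q_2^\pm|^{1/2}$ and the subscripts label the two solutions. The deterministic terms of Lemma \ref{evol} cancel in these quotients, and so do the values at time zero. Hence
\begin{equation}\label{K2}
\E\log|K(z)|\lesssim_t\sqrt{|z|/|\im z|}\qquad(|\im z|\ge1).
\end{equation}
On the circle $|z|=\rho\ge2$, the strip $|\im z|\le1$ occupies an angle $O(1/\rho)$. By \eqref{K1} and \eqref{K2},
$$\E\int_0^{2\pi}\log|K(\rho e^{i\beta})|\,d\beta\lesssim_t1+\int_0^{2\pi}|\sin\beta|^{-1/2}d\beta\lesssim1.$$
The function $\log|K|$ is nonnegative and subharmonic. Its circular means increase with $\rho$, so they are almost surely bounded, by monotone convergence. The Poisson inequality then shows that $K$ is bounded. By Liouville's theorem, $K$ is a constant element of $G$.

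This constant maps the line through $\psi^-$ for the second solution to the corresponding line for the first. As $\kappa\to\infty$, $r^-\to0$ in probability, so both lines converge to the second coordinate axis. Hence $K_{12}=0$, and $K=e^{\theta(x)J}$ for a real $\theta(x)$.

It remains to show that this phase does not depend on $x$. On any grid, the transfer matrices of $q^1(t)$ and $q^2(t)$ satisfy
$$T^j[q^1]=e^{\theta(x_{j+1})J}T^j[q^2]e^{-\theta(x_j)J}.$$
Multiply the $(1,1)$ entries and let $h\to0$ in \eqref{diag}. This shows that $e^{i\theta(x)}=e^{i\theta(0)}$. Then \eqref{off} gives $q^1(t)=e^{2i\theta(0)}q^2(t)$ almost surely. We apply this to rational $t$ and conclude by continuity.
\end{proof}

\section{Equicontinuity of the envelope}\label{sec5}

We return to the functions $W$ and $\Psi$ associated with the NLKG.

\begin{proposition}[Tightness modulo a phase]\label{tight}
There are random continuous phases $\theta_\e(t)$, independent of $\alpha$ and with $\theta_\e(0)=0$, such that the laws of
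$$(W^\e,\Psi^\e):=(e^{2i\theta_\e}W,e^{\theta_\e J}\Psi)$$
are tight along every sequence $\e\to0$, for locally uniform convergence in $(t,x,z)$.
\end{proposition}

Given two times $t,t'$, we put $N_z(x)=\Psi_z(t',x)\Psi_z(t,x)^{-1}$. Let $d$ be the right-invariant Riemannian distance on $SL_2(\C)$ given by the Hilbert-Schmidt norm. Its closed balls are compact, it is invariant under left multiplication by $e^{\theta J}$, and $d(A,B)\sim|AB^{-1}-I|$ when either side is small. Thus
$$\mathsf d(t,t')=\inf_\theta\sup_{|x|,|z|\le L}\Big\{|W(t',x)-e^{2i\theta}W(t,x)|+d\big(\Psi_z(t',x),e^{\theta J}\Psi_z(t,x)\big)\Big\}$$
satisfies the triangle inequality. We estimate it separately on short and long intervals.

\begin{lemma}[Short intervals]\label{micro}
For each $\tau>0$ there is $C_\tau$ such that, with probability tending to one,
$$\sup_{|t-t'|\le\tau\e^2}\sup_{x,z}\big(|N_z(x)-I|+|W(t',x)-W(t,x)|\big)\le C_\tau\e^{1/3}.$$
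\end{lemma}

\begin{proof}
The interval has length $O(\tau)$ in the variable $s$. On $\Omega_\e$, along a line $x=\mathrm{const}$,
$$V^\e_z\,dt=\sqrt{\e/2}\,E(ie^{-i\Theta})\varpi+O(\e^{1/3})ds,\qquad\sqrt\e\int\varpi=O_\tau(\e^{1/3}).$$
By \eqref{Lam} and the Cauchy-Schwarz inequality in time, the supremum over all such intervals of $\int\sup_{x,z}|T_zR_zT_z^{-1}|dt$ is $O_*(\sqrt\tau\e)$. So the bound on $N_z$ follows from \eqref{time}, solved by the substitution of Section \ref{sec2}.

By \eqref{gpm}, the $s$-derivative of $W$ at fixed $x$ is $\e(\mathsf j+c_\e g_+)|_0^x+O(\e^{1/3})$. Along the two boundary lines,
$$\e(\mathsf j+c_\e g_+)ds=i\sqrt{\e/2}\,e^{-i\Theta}\varpi+O(\e^{1/3})ds.$$
An integration by parts in $s$ gives the bound on $W$.
\end{proof}

For $\delta\in[\e^2,1]$, we write $\xi\prec\delta^a$ if $\PP(\Omega_\e\cap\{|\xi|>\delta^{a'}\})\lesssim_{a',n}\delta^n$ for all $a'<a$ and all $n$. This holds whenever $\xi=O_*(\delta^a)$. It is stable under products, and under maxima of $\delta^{-C}$ terms.

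\begin{lemma}[Long intervals]\label{macro}
If $\delta\in[\e^2,1]$ and $0\le t'-t\le\delta$, then $\mathsf d(t,t')\prec\delta^{1/180}$.
\end{lemma}

\begin{proof}
The identities \eqref{I} and \eqref{II} persist when $M_z$ is multiplied on the right by a matrix independent of time. So we may assume that $M_z(t)=I$. Below, $\Lambda(\cdot)$ denotes processes that are $O_*(1)$ at each time.

\emph{Step 1: a bound on $M_z$.} Take $\zeta=\bar z$. If $\mu=-1$, then $\Psi_{\bar z}^{-1}\Psi_z=\Psi_z^*\Psi_z$. If $\mu=1$, then $i\Sigma\Psi_{\bar z}^{-1}X\Psi_z=\Psi_z^*(I+O(\e^{1/3}))\Psi_z$. Let $\mathcal P$ be the real part of the trace of this matrix, integrated against a fixed bump function. By \eqref{Lam} and \eqref{I} or \eqref{II},
$$\Lambda^{-1}|M_z|^2\le\mathcal P\le\Lambda|M_z|^2,\qquad|\mathcal P'|\le\Lambda|M_z|^2.$$
Gronwall's inequality gives
$$\sup_z|M_z(t'')|^2\le\Lambda(t)\Lambda(t'')\exp\int_t^{t'}\Lambda^2\qquad(t\le t''\le t').$$
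The exponent is $O_*(\delta)$. Hence $\sup_z|M_z(t')|\prec1$ and $\int_t^{t'}\Lambda\sup_z|M_z|^2\prec\delta$.

\emph{Step 2: $N_z(x)$ is almost a rotation.} Take $\zeta=0$. Integrate \eqref{I} and \eqref{II} over $[t,t']$, against a bump of integral one and width $\ell=\delta^{3/7}$ centered at $x$. After integrating by parts in $x$, \eqref{Lam} shows that the right sides are $\prec\delta\ell^{-2}=\delta^{1/7}$. On the left sides we replace $X$ by $J$ and the averages by their values at $x$. By \eqref{holder}, the error is $\prec\ell^{1/3}+\e^{1/3}\lesssim\delta^{1/7}$. Thus, uniformly in $x$ and $z$,
$$N_0^{-1}N_z-I\prec\delta^{1/7},\qquad N_0^{-1}JN_z-J\prec\delta^{1/7}.$$
Since $N_0\in G$ and $N_0\prec1$, there are real $\theta(x)$ such that
\begin{equation}\label{rot}
\sup_{x,z}|N_z(x)-e^{\theta(x)J}|\prec\delta^{1/7}.
\end{equation}

\emph{Step 3: the rotation is almost independent of $x$.} Take a grid through $0$ of spacing $h=\delta^{1/10}\ge\e^{1/5}$, and let $z=0$. We have
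\begin{equation}\label{conj}
T^j(t')=N_0(x_{j+1})T^j(t)N_0(x_j)^{-1}.
\end{equation}
The matrices $T^j$ are close to $I$ by \eqref{holder}. Hence \eqref{rot} gives
$$T^j_{11}(t')/T_{11}^j(t)-e^{i(\theta(x_{j+1})-\theta(x_j))}\prec\delta^{1/7}.$$
Multiplying these quotients and using \eqref{diag} at both times, we get
$$e^{i\theta(x_j)}-e^{i\theta(0)}\prec\delta^{1/7}h^{-1}+h^{1/2}.$$
Between grid points we use \eqref{holder}. It follows that $\sup_{x,z}|N_z(x)-e^{\theta(0)J}|\prec\delta^{1/30}$.

\emph{Step 4: the envelope.} Now take $h=\delta^{1/60}$, and sum the $(1,2)$ entries of \eqref{conj}. By \eqref{off} and \eqref{holder},
$$\sup_x|W(t',x)-e^{2i\theta(0)}W(t,x)|\prec\delta^{1/30}h^{-1}+h^{1/3}\lesssim\delta^{1/180}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{tight}]
Apply Lemma \ref{macro} to all dyadic intervals of length at least $\e^2$, and Lemma \ref{micro} below that scale. By chaining, for every $\beta>0$,
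\begin{equation}\label{equi}
\lim_{\delta\to0}\limsup_{\e\to0}\PP\Big(\sup_{|t-t'|\le\delta}\mathsf d(t,t')>\beta\Big)=0.
\end{equation}
By Lemma \ref{static}, the pair $(W,\Psi)$ is tight at $t=0$. With \eqref{equi}, this shows that $\sup_{t,x,z}(|W|+|\Psi|)$ is bounded in probability.

We now fix the phase for $t\ge0$; negative times are handled in the same way. Let $t_0=0$. Given $t_n$ and $\theta_\e(t_n)$, choose $\theta_\e(t)$ continuously so that the matrix
$$\Psi_0^\e(t,0)\Psi_0^\e(t_n,0)^{-1}\in G$$
has a positive $(1,1)$ entry. Let $t_{n+1}$ be the first time at which its $(1,2)$ entry has modulus $\frac12$. Changing $\alpha$ conjugates $\Psi$ by a constant diagonal unitary matrix, so $\theta_\e$ does not depend on $\alpha$.

By \eqref{equi}, the gaps $t_{n+1}-t_n$ in $[0,L]$ are bounded below in probability. On $[t_n,t_{n+1}]$, the matrix above is bounded and its $(1,1)$ entry is at least $\frac12$. So if $t,t'$ lie in this interval and $\mathsf d(t,t')$ is small, the minimizing phase for $(W^\e,\Psi^\e)$ satisfies $|e^{i\theta}-1|\lesssim\mathsf d(t,t')$. Hence \eqref{equi} holds for $(W^\e,\Psi^\e)$ without the infimum over $\theta$. Together with \eqref{holder} and Cauchy's estimates in $z$, this proves tightness.
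\end{proof}

\section{Remainder estimate}\label{sec6}

Let $a=x_0<\dots<x_n=b$ be a grid of spacing $h$. We denote by $\mathcal D_h(W,\Psi)$ the difference of the two sides of \eqref{L2}, with the stochastic integral replaced by its Riemann sum:
$$\begin{aligned}
\mathcal D_h=\int_a^b\Psi_{\bar z}^{-1}\Psi_z\,dx\,\Big|_0^t+2(z-\bar z)\int_0^t\Big\{&(z+\bar z)\int_a^b\Psi_{\bar z}^{-1}J\Psi_z\,dx\\
&+\sum_{j<n}\Psi_{\bar z}(x_j)^{-1}E(\Delta_jW)\Psi_z(x_j)\Big\}dt'.
\end{aligned}$$

\begin{proposition}[Remainder estimate]\label{rem}
For all $t$, $z$, $a<b$ and $\beta>0$,
$$\lim_{h\to0}\limsup_{\e\to0}\PP(|\mathcal D_h(W,\Psi)|>\beta)=0.$$
\end{proposition}

In view of \eqref{exp}, we have to eliminate $g_-$ and $g_0$. Neither is small at a fixed time, but their time averages are.

\begin{lemma}[Time averages]\label{avg}
Let $g\in\{g_-,g_0\}$, let $\mathcal I$ be a bounded interval, and put $\mathcal G(t)=\int_{\mathcal I}g(t,x)dx$. Then $\|\mathcal G(t)\|_{L^2(\PP)}\lesssim1$, and
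$$\lim_{\tau\to\infty}\limsup_{\e\to0}\sup_t\Big\|\frac1{\tau\e^2}\int_t^{t+\tau\e^2}\mathcal G\,dt'\Big\|_{L^2(\PP)}=0.$$
\end{lemma}

\begin{proof}
Consider $g_-$ first. By the spectral gap, $\|\int\chi g_-\|_{L^2(\PP)}\lesssim\|\chi\|_{L^2}$. So we may replace $\mathbf 1_{\mathcal I}$ by a function $\chi\in C_c^\infty$. Then \eqref{gpm} and integration by parts give
$$\frac{d\mathcal G}{ds}=2i\omega\mathcal G+O_{L^2(\PP)}(\e^{1/2}).$$
Hence the average is $O(\tau^{-1}+\e^{1/2})$.

For $g_0$, let $\Gamma_\e(s,y)=\E\,P(\phi(s,y))P(\phi(0,0))$. By stationarity,
$$|\E\,\mathcal G(t)\overline{\mathcal G(t')}|\le|\mathcal I|\,\|\Gamma_\e(s-s',\cdot)\|_{L^1}.$$
The value $\phi(s,y)$ depends only on the data in $[y-|s|,y+|s|]$. Since $P$ is odd, the Markov property and the spectral gap give
$$|\Gamma_\e(s,y)|\lesssim e^{-c(|y|-|s|)_+}.$$

Let $\phi^0(0,\cdot)$ be the stationary Ornstein-Uhlenbeck process with generator $\mathcal L_0$, driven by the same Brownian motion as $\phi(0,\cdot)$. Evolve it by the linear Klein-Gordon equation, with the same initial velocity as $\phi$. By Lemma \ref{gibbs}, $\|\phi-\phi^0\|_{L^p(\PP)}\lesssim_p\e$ at $s=0$. By d'Alembert's formula and Gronwall's inequality, the same holds for bounded $s$. Therefore $\Gamma_\e(s,\cdot)\to\Gamma_0(s,\cdot)$ in $L^1$, locally uniformly in $s$, where $\Gamma_0$ is computed with $\phi^0$.

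The field $\phi^0$ is Gaussian, with covariance
$$\mathcal C(s,y)=\frac1{2\pi}\int_\R\frac{\cos(s\langle\xi\rangle)}{\langle\xi\rangle^2}e^{iy\xi}d\xi.$$
By \eqref{orth}, $P$ is a combination of the Hermite polynomials of degrees three and five. Hence $|\Gamma_0|\lesssim|\mathcal C|^3$, and
$$\|\Gamma_0(s,\cdot)\|_{L^1}\lesssim\|\mathcal C(s,\cdot)\|_{L^\infty}\|\mathcal C(s,\cdot)\|_{L^2}^2.$$
The $L^2$ norm is bounded, by Plancherel's theorem. The $L^\infty$ norm tends to zero as $|s|\to\infty$, by van der Corput's lemma on bounded frequency intervals and the integrability of $\langle\xi\rangle^{-2}$. Averaging over $s$ and $s'$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rem}]
Let $H(t')$ be a polynomial in the entries of $\Psi_z(t',\cdot)$ and $\Psi_{\bar z}(t',\cdot)$ at finitely many points. We claim that
\begin{equation}\label{HG}
\int_0^tH\mathcal G\,dt'\to0\quad\text{and}\quad\int_0^tH\overline{\mathcal G}\,dt'\to0\qquad\text{in probability}.
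\end{equation}
To see this, split $[0,t]$ into intervals of length $\tau\e^2$ and a shorter remaining interval. By Proposition \ref{tight}, $\sup|H|$ is bounded in probability. By Lemma \ref{micro}, the largest oscillation of $H$ on these intervals tends to zero in probability. Since $\E\int|\mathcal G|\lesssim1$, we may freeze $H$ on each interval. Then \eqref{HG} follows from Lemma \ref{avg}, on letting $\e\to0$ and then $\tau\to\infty$.

Now integrate \eqref{I}, with $\zeta=\bar z$, over $[0,t]\times[a,b]$. To the term containing $Y$ we apply \eqref{exp} and Lemma \ref{osc} with $g=g_++g_-$. The drift $d_p=-\mu k$ cancels the term $\mu kJ$ in \eqref{exp}; this is the reason for the choice of $c_\e$. The Riemann sum for $g_+$ is the one in $\mathcal D_h$. The time integral of the Riemann sum for $g_-$ tends to zero by \eqref{HG}. The remaining error is $\sup_{t'}|M_z|^2\,O_*(h^{1/2})$.

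It remains to treat the terms containing $R_z$ and $R_{\bar z}$. Fix $x\in[a,b]$, and apply Lemma \ref{osc} with $g=g_0$ on a grid between $0$ and $x$. This time there is no drift. By \eqref{HG}, the time integrals of the Riemann sums tend to zero. Since this grid can be arbitrarily fine, the time integrals of the $R$-terms tend to zero in probability for each $x$. By \eqref{Lam}, they are bounded by $\sup_{t'}|M_z|^2\,O_*(1)$ uniformly in $x$. So their integrals over $[a,b]$ also tend to zero in probability.
\end{proof}

\section{Proof of the main results}\label{sec7}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{tight}, every sequence $\e\to0$ has a subsequence along which $(W^\e,\Psi^\e)$ converges in law, say to $(W^0,\Psi^0)$. We check that $q=\partial_xW^0$ is a white noise solution.

We have $W^\e(t,x)=e^{2i\theta_\e(t)-i\alpha}\int_0^xq_\e(t)$, where $\alpha$ is uniform and independent of $(\theta_\e,q_\e)$. So $W^\e(t,\cdot)$ has the same law as $W(t,\cdot)$. By Lemma \ref{static}, $q(t)$ is white noise. The normalization, symmetry and analyticity of $\Psi^\e$ pass to the limit.

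The estimate \eqref{euler} is unaffected by the rotation $\theta_\e$. By Fatou's lemma it holds, for every $h$, with $\Psi^0_z(t,x_n)\Psi^0_z(t,x_0)^{-1}$ on the left and $W^0$ on the right. Letting $h\to0$ gives \eqref{L1}.

The functional $\mathcal D_h$ is continuous and is also unaffected by $\theta_\e$. By Proposition \ref{rem}, $\mathcal D_h(W^0,\Psi^0)\to0$ in probability as $h\to0$. At each time, the Riemann sum in $\mathcal D_h(W^0,\Psi^0)$ differs from the stochastic integral by $|\Psi_z^0(t',a)|^2O_{L^2(\PP)}(h^{1/2})$. This proves \eqref{L2}, and so white noise solutions exist.

To construct $\Phi$, we use the argument of Yamada and Watanabe \cite{YW}. Disintegrate the law of $(q,\Psi^0)$ with respect to $q(0)$, and take two conditionally independent copies. By Proposition \ref{unique} they agree in $\mathcal Y$. Hence the conditional law of $q$ in $\mathcal Y$ is almost surely a point mass, which we call $\Phi(q(0))$. Coupling any other white noise solution to this one in the same way proves $(i)$. In particular, $\Phi$ depends only on $\mu$.

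If $(q,\Psi)$ is a solution and $\theta$ is a constant, then $(e^{2i\theta}q,e^{\theta J}\Psi e^{-\theta J})$ is also a solution. Therefore $\Phi(e^{2i\theta}q_0)=\Phi(q_0)$ almost surely. By Fubini's theorem, $\Phi(e^{-i\alpha}q_0)=\Phi(q_0)$ almost surely.

We turn to $(ii)$. The proof of Lemma \ref{static} applies to each fixed $\alpha$, so $q_\e(0)$ converges in law to white noise. Suppose that $q_\e(0)\to q_0$ in probability. The laws of $(q_0,\Phi(q_0),\alpha,W^\e,\Psi^\e)$ are tight. In every limit, $\partial_xW^0$ is a white noise solution with data $e^{-i\alpha}q_0$, and so it equals $\Phi(q_0)$ in $\mathcal Y$. Since $\partial_xW^\e=q_\e$ in $\mathcal Y$, every limit law of $(\Phi(q_0),q_\e)$ is supported on the diagonal. This is \eqref{conv}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $\PP_\e$ be the Gibbs measure, and let $\PP_\e'$ be its translate by $(h^0,h^1)=(h^0_\e,h^1_\e)$. If the translation is smooth and compactly supported, the relative entropy of $\PP_\e'$ with respect to $\PP_\e$ is the mean increase of the exponent in \eqref{Gibbs}, namely
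$$\frac3{4\e}\int_\R\Big\{\frac12(h^1)^2+\frac12(\partial_yh^0)^2+\E\big[F(u_\e+h^0)-F(u_\e)\big]\Big\}dy.$$
Since $\E f(u_\e)=0$ and $\|h^0\|_{L^\infty}\lesssim1$, this is $\lesssim\e^{-1}\|(h^0,h^1)\|_{H^1\times L^2}^2\lesssim1$. By lower semicontinuity of entropy, the bound holds for general $(h^0,h^1)$. In particular, $\PP'_\e$ is absolutely continuous with respect to $\PP_\e$, so the solution exists. The entropy inequality \cite[Appendix 1]{KL} gives, for every event $B$,
\begin{equation}\label{ent}
\PP_\e'(B)\le\frac{C}{\log(1/\PP_\e(B))}.
\end{equation}

Let $0<\beta<1$. By Lusin's theorem there is a compact set $\mathcal K\subset\mathcal X$ on which $\Phi$ is continuous, and which contains both $q_0$ and $q_0+\psi_0$ with probability at least $1-\beta$. Let $\mathcal U$ be an open neighborhood in $\mathcal X\times\mathcal Y$ of the graph of $\Phi|_{\mathcal K}$. By Theorem \ref{main},
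$$\limsup_{\e\to0}\PP\big((q_\e(0),q_\e)\notin\mathcal U\big)\le\beta.$$
By \eqref{ent}, the same holds for $(q'_\e(0),q'_\e)$, with $C/\log(1/\beta)$ in place of $\beta$.

Now $q_\e'(0)\to q_0+\psi_0$ in probability, and $\Phi|_{\mathcal K}$ is uniformly continuous. Given $\beta'>0$, we choose $\mathcal U$ sufficiently small and obtain
$$\limsup_{\e\to0}\PP\big(\mathrm{dist}_L(q_\e',\Phi(q_0+\psi_0))>\beta'\big)\le\beta+\frac C{\log(1/\beta)}.$$
Letting $\beta\to0$ completes the proof.
\end{proof}

\end{document}
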